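\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Examples}[Theorem]{Examples}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Koszulness of Representable Discrete Polymatroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
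We prove that, in characteristic zero, the base ring of every representable
discrete polymatroid is Koszul. This answers a question of Herzog and Hibi for
all such polymatroids. In particular, every torus orbit closure in a complex
Grassmannian has a Koszul coordinate ring.
\end{abstract}

\maketitle

\section{Koszulness of base rings}

Let $S=K[x_1,\dots,x_n]$, where $K$ is a field, and let
$\cP\subset\ZZ_{\ge0}^n$ be a discrete polymatroid with set of bases
$\cB(\cP)$. Its \emph{polymatroidal ideal} is
$I(\cP)=({\bf x}^b:b\in\cB(\cP))$, and its \emph{base ring} is
$$
K[\cB(\cP)]=K[{\bf x}^bt:b\in\cB(\cP)]\subset S[t].
$$
A standard graded $K$-algebra $R$ is \emph{Koszul} if $\Tor_p^R(K,K)_q=0$ for
all $q\ne p$. An algebra defined by a quadratic Gr\"obner basis is Koszul, and
a Koszul algebra is defined by quadrics. White \cite{W} conjectured that base
rings of matroids are defined by quadrics. The following stronger question was
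raised in \cite{HH}, and it is part of the last question of Ficarra's paper
\cite{F}.

\begin{Question}\label{Q:HH}
\textup{(Herzog--Hibi)} Is the base ring of a discrete polymatroid Koszul?
\end{Question}

Positive answers are known for special families, such as polymatroids of
Veronese type \cite{St}, transversal polymatroids \cite{C} and lattice path
polymatroids \cite{Sch}. Quadratic generation is known for more classes, see
\cite{B,LM,HMW,Er}. On the other hand, the toric ideal of a matroid need not
have a quadratic Gr\"obner basis \cite{BCLLM,DFMR}, and it need not be
generated by symmetric exchange binomials \cite{L}.

\section{Representable Polymatroids}

Put $E=[n]$. For $a\in\ZZ^n$ and $F\subseteq E$, write
$a(F)=\sum_{i\in F}a_i$. Set functions of this form are called
\emph{modular}. All our set functions are integer valued and vanish at
$\emptyset$.

A \emph{representation} is a surjective linear map
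$$
\pi\colon V=V_1\oplus\dots\oplus V_n\longrightarrow W
$$
of finite dimensional vector spaces. We set
$$
N=\ker\pi,\quad V_F=\bigoplus_{i\in F}V_i,\quad W_F=\pi(V_F),\quad
N_F=N\cap V_F,\quad r(F)=\dim W_F.
$$
Then $r$ is the rank function of a discrete polymatroid, whose bases are the
$b\in\ZZ^n$ with $b(E)=r(E)$ and $b(F)\le r(F)$ for all $F$. Such polymatroids
are called \emph{representable}. Our main result is the following.

\begin{Theorem}\label{Thm:Main}
Let $\cP$ be a discrete polymatroid which is representable over a field of
characteristic zero. Then $K[\cB(\cP)]$ is Koszul for every field $K$ of
characteristic zero.
\end{Theorem}

Base rings are defined over $\mathbb Q$, and Koszulness is insensitive to
field extensions. So from now on $K$ has characteristic zero and all vector
spaces are over $K$.

The heart of the proof is a vanishing theorem for tensor powers of $W$, Theorem
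\ref{Thm:Van}. In geometric terms it concerns the tautological bundles of
Berget, Eur, Spink and Tseng \cite{BEST} on the permutohedral variety, described
by Klyachko's filtrations \cite{Kl}. Eur \cite{Eu} proved vanishing theorems for
exterior and symmetric powers of these bundles, and Liu \cite{Liu} reduced
White's conjecture to a problem on their cohomology. We borrow this point of
view, but we work directly with vector spaces and do not use those results.

\begin{Examples}\label{Ex}
The theorem applies in the following cases.

(a) Graphic, cographic and, more generally, regular matroids are representable
over $\mathbb Q$.

(b) Products of polymatroidal ideals correspond to sums of rank functions, and
hence to direct sums of representations. So the class of ideals $I(\cP)$ with
$\cP$ representable is closed under products. It contains the monomial prime
ideals, so we recover Conca's theorem \cite{C} in characteristic zero.

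(c) The coordinate ring of a torus orbit closure in a complex Grassmannian, in
the Pl\"ucker embedding, is the base ring of a matroid representable over
$\mathbb C$.

(d) Adding the summand $V_{n+1}=W$, mapped identically to $W$, gives the
polymatroid with bases $(a,r(E)-a(E))$, $a\in\cP$. Its base ring is isomorphic
to $K[\cP]=K[{\bf x}^at:a\in\cP]$.
\end{Examples}

\section{Filtered spaces and their homology}

A subset of $E$ is \emph{proper} if it is different from $\emptyset$ and $E$.
Suppose that subspaces $\cK_F$ of a vector space $U$ are given, for $F$ in some
family of proper sets. The associated chain complex has terms
$$
C_0=U,\qquad
C_j=\bigoplus_{F_1\subsetneq\dots\subsetneq F_j}
\cK_{F_1}\cap\dots\cap\cK_{F_j},
$$
and its differential is the alternating sum of the inclusions obtained by
omitting one set. For a complex $C$ we write $\tp C\le s$ if $H_j(C)=0$ for all
$j>s$, and we put $C[1]_j=C_{j-1}$.

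A \emph{filtered space} is a finite dimensional space $U$ with an integer
$\deg U$ and a finite decreasing $\ZZ$-filtration for each proper set $F$. We
require that the filtrations along any chain of sets have a common adapted
basis. We write $\ord_F(u)$ for the largest index of a step containing $u$, and
we put $\ord_\emptyset(u)=0$ and $\ord_E(u)=\deg U$ for $u\ne0$. Duals, tensor
products, and exterior and symmetric powers are filtered in the usual way. For
a set function $\theta$, the \emph{twist} $U(\theta)$ is the space $U$ with
orders $\ord_F-\theta(F)$. The field $K$ is a filtered space with all orders
zero. We denote by $C(U)$ the complex associated with the subspaces
$\{\ord_F>0\}$, for all proper $F$. It does not depend on $\deg U$.

We regard $V,W,N$ as filtered spaces of degree $1$. A nonzero vector has order
$1$ at $F$ if it lies in $V_F,W_F,N_F$, respectively, and order $0$ otherwise.
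Thus $\det W^*=K(r)$. A \emph{resolution} of $U$ is a finite complex
$0\to U\to T^0\to T^1\to\cdots$ of filtered spaces of the same degree which,
for each chain, is split exact compatibly with the filtrations of that chain.
Resolutions can be twisted and tensored, and $C(-)$ turns them into exact
sequences of complexes.

\begin{Lemma}\label{Lem:Res}
Let $k\ge d\ge0$. Then $W^{\otimes d}(kr)$ has a resolution in which $T^u$ is a
direct summand of a direct sum of modular twists of $(N^*)^{\otimes u}$. The
same holds with $W$ and $N^*$ interchanged.
\end{Lemma}

\begin{proof}
The sequence $0\to N\to V\to W\to0$ splits compatibly with any chain. Hence the
Koszul complexes
$$
0\to{\textstyle\bigwedge^a}W^*\to
\big({\textstyle\bigwedge^{a-u}}V^*\otimes\mathrm{Sym}^uN^*\big)_{u\ge0},
\qquad
0\to{\textstyle\bigwedge^a}N\to
\big({\textstyle\bigwedge^{a-u}}V\otimes\mathrm{Sym}^uW\big)_{u\ge0}
$$
are resolutions. Exterior powers of $V$ and $V^*$ are sums of modular twists of
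$K$, and symmetric powers are summands of tensor powers. Now $K(r)$ and $W(r)$
are exterior powers of $W^*$. Up to a modular twist, $K(r)$ and $N^*(r)$ are
exterior powers of $N$. Tensoring the corresponding resolutions gives the
result.
\end{proof}

Let $\theta$ be submodular. The minimizers of $\theta$ among the supersets of
$F$ are closed under unions. We call the largest one the \emph{closure}
$\overline F$ of $F$. Thus $\theta(\overline F)\le\theta(F)$, and $F$ is
\emph{closed} if and only if $\theta(G)>\theta(F)$ for all $G\supsetneq F$. If
$F\subseteq G$, then
$\theta(\overline F\cap\overline G)\ge\theta(\overline F)$, so
$\theta(\overline F\cup\overline G)\le\theta(\overline G)$ and
$\overline F\subseteq\overline G$. In particular, intersections of closed sets
are closed.

\begin{Lemma}\label{Lem:Closed}
Let $\cK_F\subseteq U$ be given for all proper $F$, and put $\cK_E=0$. If
$\cK_F\subseteq\cK_{\overline F}$ for all $F$, then restricting the associated
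complex to chains of closed sets does not change its homology.
\end{Lemma}

\begin{proof}
Regard chains with a repetition as zero. Taking closures defines a retraction
onto the subcomplex. It is homotopic to the identity through the prism operator
$$
(F_1,\dots,F_j)\longmapsto\sum_i(-1)^{i-1}
(F_1,\dots,F_i,\overline{F_i},\dots,\overline{F_j}).
$$
By hypothesis, both maps respect the coefficient spaces.
\end{proof}

Call $U$ \emph{increasing} if $\ord_F\le\ord_G$ whenever
$\emptyset\subseteq F\subseteq G\subseteq E$, and \emph{decreasing} if the
opposite inequalities hold. For instance, $W^{\otimes d}$ is increasing and
$(N^*)^{\otimes d}$ is decreasing. Let $U^c$ be the space $U$ with orders
$\ord_{E\setminus F}-\deg U$. Then $U(\theta)^c=U^c(\theta^c)$, where
$\theta^c(F)=\theta(E\setminus F)-\theta(E)$ is submodular if $\theta$ is. If
$\deg U=0$, then $C(U^c)\cong C(U)$.

\begin{Proposition}\label{Prop:Mon}
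Let $U$ be increasing of degree $d$, or decreasing of degree $-d$. If $\theta$
is submodular and $\theta(E)=\deg U$, then
$\tp C(U(\theta))\le\max\{0,d-1\}$.
\end{Proposition}

\begin{proof}
Passing to $U^c$ if necessary, we may assume that $U$ is increasing. Lemma
\ref{Lem:Closed} applies to $\cK_F=\{\ord_F>\theta(F)\}$, so we restrict to
closed sets. They all contain $G_0=\overline\emptyset$. If $\theta(G_0)<0$,
then $G_0$ is proper and $\cK_{G_0}=U$, so the complex is a cone and is exact.
Otherwise $\theta$ is strictly increasing on proper closed sets, with values in
$\{0,\dots,d-1\}$, and only $G_0$ has value $0$. So chains have at most $d$
members. If $d\ge1$, every chain with $d$ members begins with $G_0$, and
omitting $G_0$ shows that the differential is injective on $C_d$.
\end{proof}

\begin{Proposition}\label{Prop:Low}
Let $0\le d\le m$. Suppose that $\theta-mr$ is submodular and that
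$\theta(E)\in\{d-1,d\}$. Then $\tp C(W^{\otimes d}(\theta))\le0$.
\end{Proposition}

\begin{proof}
Put $s=d-\theta(E)$. Twist the resolution of $W^{\otimes d}(dr)$ from Lemma
\ref{Lem:Res} by the submodular function $\theta-dr$. Its term $T^u$ becomes a
summand of a sum of spaces $(N^*)^{\otimes u}(g)$, with $g$ submodular and
$g(E)=-u-s$. If we declare the degree of $(N^*)^{\otimes u}$ to be $-u-s$, this
space is still decreasing, and the complex is unchanged. Proposition
\ref{Prop:Mon} gives $\tp C(T^u)\le u$. Thus $H_{j+u}(C(T^u))=0$ for all
$j\ge1$ and all $u$, and the claim follows by dimension shifting.
\end{proof}

Finally, we describe what happens when a single subspace $\cK_G$ is enlarged to
$\cK'_G$. Assume that, along each chain, all the subspaces involved are spanned
by subsets of one basis. The quotient of the new complex by the old one is
supported on the chains through $G$. The coefficient space of such a chain is
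the intersection, over its members $F$, of the images of $\cK_F\cap\cK'_G$ in
$\cK'_G/\cK_G$, where $G$ itself imposes no condition.

The basic case is $U=W^{\otimes d}$ and $\cK_F=\{\ord_F>\psi(F)\}$. We call
$\psi$ the \emph{threshold}. Suppose that $\psi(G)$ is lowered from $a$ to
$a-1$. Then $\cK'_G/\cK_G=\gr_G^aW^{\otimes d}$ is a sum of $\binom da$ copies
of $W_G^{\otimes a}\otimes(W/W_G)^{\otimes(d-a)}$. Sets below $G$ impose
conditions on the first factor only, and sets above $G$ on the second only.
Hence the quotient complex is a direct sum of copies of
\begin{equation}\label{eq:split}
\big(C_{<G}(a,\psi)\otimes C_{>G}(d-a,\psi-a)\big)[1].
\end{equation}
Here $C_{<G}(a,\psi)$ is the complex of $W_G^{\otimes a}$ with threshold $\psi$
on the members $F\subsetneq G$ of our family. Likewise, $C_{>G}(b,\varphi)$ is
the complex of $(W/W_G)^{\otimes b}$ with threshold $\varphi$ on the members
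$F\supsetneq G$, the orders being induced by the subspaces $W_F/W_G$.

\section{Small closed sets}

Fix $m\ge1$. For $\emptyset\ne L\subseteq E$, let $\chi_L(F)$ be $1$ if
$L\subseteq F$ and $0$ otherwise. We call $\theta$ \emph{$m$-admissible} if
$$
\theta=mr-a-\chi_{L_1}-\dots-\chi_{L_s}
$$
with $a$ modular and $s\ge0$. Then $\theta-mr$ and $\theta$ are submodular. For
$G\subsetneq F$, the function $H\mapsto\theta(G\cup H)-\theta(G)$ on the
subsets of $F\setminus G$ is $m$-admissible for the representation
$V_{F\setminus G}\to W_F/W_G$.

In this section $\theta$ is $m$-admissible, $\theta(F)>0$ for all
$F\ne\emptyset$, and $\theta(E)>m$. A proper closed set $F$ is \emph{small} if
$\theta(F)\le m$, and \emph{large} otherwise. Let $\cL$ be the poset of small
sets. Every nonempty closed subset of a small set is small. Our aim is to build
the family $(W_F)_{F\in\cL}$ in simple steps.

\begin{Proposition}\label{Prop:Elim}
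There is a finite sequence of families $(X_F)_{F\in\cL}$ of subspaces
$X_F\subseteq W_F$, each increasing in $F$, which starts with the zero family
and ends with $(W_F)$, and which has the following property. If $X$ follows
$X'$, then there are a small set $P$ and a set $L\supsetneq P$ such that, with
$$
\cM=\{F\in\cL:P\subseteq F,\ L\not\subseteq F\},
$$
we have $X_F=X'_F$ for $F\notin\cM$, while
\begin{equation}\label{eq:step}
X_F=X'_F+W_P\quad\text{and}\quad X'_F\cap W_P=X'_P\qquad\text{for }F\in\cM.
\end{equation}
\end{Proposition}

The proof rests on two counting arguments. For $\cI\subseteq\cL$ put
$$
[\cI]=\bigcup_{F\in\cI}F,\qquad N(\cI)=\sum_{F\in\cI}N_F,\qquad
\kappa(\cI)=\dim N_{[\cI]}/N(\cI).
$$
We write $\cI_{\le P}$ and $\cI_{<P}$ for the members of $\cI$ contained,
respectively strictly contained, in $P$. For each small $F$ choose a complement
$N_F^0$ of $N(\cL_{<F})$ in $N_F$. If $\cI$ is an order ideal of $\cL$, the map
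$\bigoplus_{F\in\cI}N_F^0\to N(\cI)$ is surjective. Let $z(\cI)$ be the
dimension of its kernel, and define
$$
\Theta(\cI)=m\dim V_{[\cI]}-a([\cI])
-\#\{i:L_i\text{ lies in a member of }\cI\}-m\sum_{F\in\cI}\dim N_F^0.
$$
Since $\cL\cup\{\emptyset\}$ is closed under intersections, there are weights
$w(F)$ with $\Theta(\cI)=\sum_{F\in\cI}w(F)$ for all order ideals $\cI$. From
$r(F)=\dim V_F-\dim N_F$ we get
\begin{equation}\label{eq:Theta}
\Theta(\cI)\ge\theta([\cI])+m\kappa(\cI)-mz(\cI),\qquad
\Theta(\cL_{\le P})=\theta(P)-mz(\cL_{\le P}).
\end{equation}

\begin{Lemma}\label{Lem:Free}
We have $z(\cI)=0$ for every order ideal $\cI$ of $\cL$.
\end{Lemma}

\begin{proof}
Let $\cI$ be minimal with $z=z(\cI)>0$, and let $P_1,\dots,P_q$ be its maximal
members. Let $\cI_k$ consist of the members contained in at least $k$ of the
$P_i$, and put $\Sigma_i=(\cI_2)_{\le P_i}$.

Let $(y_F)$ be a nonzero element of the kernel. By minimality $y_{P_i}\ne0$.
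Hence the vector
$$
\sum_{F\subseteq P_i}y_F=-\sum_{F\not\subseteq P_i}y_F
$$
does not lie in $N(\cL_{<P_i})$. Comparing the supports of the two sides, we
see that it lies in $N_{[\Sigma_i]}$. It follows that $q\ge2$, that
$\kappa(\Sigma_i)\ge z$, and that the closure of $[\Sigma_i]$ is $P_i$. By
\eqref{eq:Theta} and minimality, $\Theta(\cL_{\le P_i})=\theta(P_i)$ and
$\Theta(\Sigma_i)\ge\theta(P_i)+mz$. Since $\cI\setminus\cI_2$ is the disjoint
union of the sets $\cL_{\le P_i}\setminus\Sigma_i$, we obtain
$\Theta(\cI_2)\ge\Theta(\cI)+qmz$.

Let $\mu=\max_i\theta(P_i)\le m$. The set $[\cI]$ strictly contains each closed
set $P_i$, so $\Theta(\cI)>\mu-mz$. Also $\Theta(\cI_k)\ge0$ for $k\ge2$.
Therefore
$$
q\mu\ \ge\ \sum_i\theta(P_i)\ =\ \sum_{k\ge1}\Theta(\cI_k)\ \ge\
2\Theta(\cI)+qmz\ >\ 2\mu+(q-2)mz.
$$
This is impossible, because $q\ge2$ and $\mu\le mz$.
\end{proof}

Call $\cA\subseteq\cL$ \emph{good} if $\cA\cup\{\emptyset\}$ is closed under
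intersections and $\kappa(\cA_{\le F})=0$ for all $F\in\cL$. The family $\cL$
itself is good.

\begin{Lemma}\label{Lem:Leaf}
A nonempty good family $\cA$ has a member $P$ which has at most one upper cover
in $\cA$ and satisfies $\kappa(\cA_{<P})=0$.
\end{Lemma}

\begin{proof}
We evaluate $\Theta$ on an order ideal of $\cA$ by passing to the order ideal
of $\cL$ it generates. This passage preserves unions and intersections. So
$\Theta$ is again a sum of weights, now over the members of $\cA$. By
\eqref{eq:Theta} and Lemma \ref{Lem:Free}, it is positive on nonempty order
ideals, and $\Theta(\cA_{\le P})=\theta(P)$ for $P\in\cA$.

Suppose that the lemma fails, and let $P\in\cA$ have at most one upper cover.
Then $\kappa(\cA_{<P})>0$. The closure $F$ of $[\cA_{<P}]$ equals $P$, for
otherwise $\cA_{<P}=\cA_{\le F}$ would contradict goodness. Thus
\begin{equation}\label{eq:double}
\Theta(\cA_{<P})\ge\theta(P)+m\ge2\theta(P).
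\end{equation}

For $P\in\cA\cup\{E\}$, let $\Sigma(P)$ be the order ideal of those members of
$\cA_{<P}$ which lie in some member of $\cA$ incomparable with $P$. We prove by
induction on $|P|$ that
\begin{equation}\label{eq:claim}
\Sigma(P)=\cA_{<P}\qquad\text{or}\qquad\Theta(\cA_{<P})<\Theta(\Sigma(P)).
\end{equation}
For $P=E$ this is the desired contradiction, since $\Sigma(E)$ is empty.

Assume that $\cA_{<P}\setminus\Sigma(P)$ is nonempty, with maximal members
$P_1,\dots,P_q$. A member of $\cA$ which strictly contains $P_i$ must contain
$P$. So $P_i$ has at most one upper cover, and
$\Theta(\Sigma(P_i))\ge2\theta(P_i)$ by \eqref{eq:double} and induction. Let
$\cI_k$ consist of the members of $\cA$ contained in at least $k$ of the $P_i$.
Put $\Sigma'=\Sigma(P)\cap\cI_1$ and $\cJ=\cI_2\cup\Sigma'$.

We have $\Sigma(P_i)=\cJ_{\le P_i}$. Indeed, the sets $P_j$ with $j\ne i$, and
the members incomparable with $P$, are incomparable with $P_i$. Conversely, a
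member incomparable with $P_i$ is incomparable with $P$, or belongs to
$\Sigma(P)$, or lies in some $P_j$ with $j\ne i$. Hence $\cI_1\setminus\cJ$ is
the disjoint union of the sets $\cA_{\le P_i}\setminus\Sigma(P_i)$, and
$$
\Theta(\cI_2)+\Theta(\Sigma')\ \ge\ \Theta(\cJ)\ \ge\
\Theta(\cI_1)+\sum_i\theta(P_i)\ \ge\ 2\Theta(\cI_1)+\Theta(\cI_2).
$$
Thus $\Theta(\Sigma')>\Theta(\cI_1)$. As $\cA_{<P}=\Sigma(P)\cup\cI_1$, we get
$$
\Theta(\cA_{<P})=\Theta(\Sigma(P))+\Theta(\cI_1)-\Theta(\Sigma')
<\Theta(\Sigma(P)),
$$
which proves \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Elim}]
To a good family $\cA$ we attach the spaces $X_F=W_{[\cA_{\le F}]}$. Suppose
$\cA\ne\emptyset$, and choose $P$ as in Lemma \ref{Lem:Leaf}. Let $L$ be its
upper cover, or $L=E$ if there is none. It suffices to show that
$\cA'=\cA\setminus\{P\}$ is good and that its family $X'$ is related to $X$ as
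stated. We can then descend from $\cL$ to the empty family.

The family $\cA'\cup\{\emptyset\}$ is closed under intersections, since $P$ is
not an intersection of larger members. If $F\notin\cM$, removing $P$ changes
neither $[\cA_{\le F}]$ nor $N(\cA_{\le F})$. Let $F\in\cM$, and put
$A=[\cA'_{\le F}]$. No member of $\cA'_{\le F}$ contains $P$, so
$A\cap P=[\cA_{<P}]$. As $\cA$ is good,
$$
N_{A\cup P}=N(\cA'_{\le F})+N_P.
$$
Intersecting with $V_A$ gives $N_A=N(\cA'_{\le F})+N_{A\cap P}$. This equals
$N(\cA'_{\le F})$ because $\kappa(\cA_{<P})=0$. So $\cA'$ is good. Finally, let
$\pi(x)=\pi(y)$ with $x\in V_P$ and $y\in V_A$. Write $x-y=x'+y'$ with
$x'\in N_P$ and $y'\in N_A$. Then $x-x'=y+y'\in V_{A\cap P}$. Hence
$W_A\cap W_P=W_{A\cap P}$, and \eqref{eq:step} follows.
\end{proof}

\section{A vanishing theorem for tensor powers}

\begin{Theorem}\label{Thm:Van}
Let $m\ge1$, let $\theta$ be $m$-admissible, and let $0\le d\le\theta(E)$. Then
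$$
\tp C(W^{\otimes d}(\theta))\le\max\{0,d-m\}.
$$
\end{Theorem}

\begin{proof}
We use induction on $n+d$. Subtracting a multiple of $\chi_E$, we may assume
that $\theta(E)=d$. By Proposition \ref{Prop:Low} we may assume that $d>m$. By
Lemma \ref{Lem:Closed} we may restrict to proper closed sets. Unless stated
otherwise, all complexes below are formed with closed sets only.

The induction hypothesis will be used in the following form.
\begin{enumerate}
\item[$(*)$] Let $G\subsetneq F$ be closed, with $(G,F)\ne(\emptyset,E)$. Let
$\psi$ be $\theta-\theta(G)$, or $\theta-\theta(G)-\chi_L$ with
$L\not\subseteq G$, and let $0\le b\le\psi(F)$. Then the complex of
$(W_F/W_G)^{\otimes b}$ with threshold $\psi$ on the closed sets strictly
between $G$ and $F$ has $\tp\le\max\{0,b-m\}$.
\end{enumerate}
Indeed, $\psi$ is $m$-admissible on the interval from $G$ to $F$. Lemma
\ref{Lem:Closed} applies there because $\psi(\overline H)\le\psi(H)$ and
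$b\le\psi(F)$.

Let $G_0=\overline\emptyset$. If $\theta(G_0)<0$, our complex is a cone. If
$\theta(G_0)=0$ and $G_0\ne\emptyset$, intersecting all coefficient spaces with
$\{\ord_{G_0}>0\}$ gives a subcomplex which is a cone. The quotient is
$C_{>G_0}(d,\theta)$, and $(*)$ finishes the proof. So we may assume that
$G_0=\emptyset$, which is the setting of Section 4.

We single out the last tensor factor. Write $W^{\otimes d}=U\otimes W$ with
$U=W^{\otimes(d-1)}$. For a family $X$ of subspaces $X_F\subseteq W_F$, let
$D(X)$ be the complex associated with
$$
\cK_F=\{u\in U:\ord_F(u)>\theta(F)\}\otimes W
+\{u\in U:\ord_F(u)\ge\theta(F)\}\otimes X_F.
$$
We must show that $\tp D(X)\le d-m$ when $X_F=W_F$ for all $F$. Extend the
families of Proposition \ref{Prop:Elim} by putting $X_F=W_F$ for large $F$, and
let $X^0$ be the first one. It is enough to prove three facts:
\begin{enumerate}
\item[(a)] $\tp D(0)\le d-m$.
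\item[(b)] $\tp\big(D(X^0)/D(0)\big)\le d-m$.
\item[(c)] $\tp\big(D(X)/D(X')\big)\le d-m$ whenever $X$ follows $X'$.
\end{enumerate}
Note that a chain of proper closed sets strictly above a closed set $F$ has at
most $d-\theta(F)-1$ members.

\medskip
\emph{Proof of} (a): The complex $D(0)$ has the homology of
$C(U(\theta))\otimes W$, so this follows by induction.

\medskip
\emph{Proof of} (b): Enlarge $X_F$ from $0$ to $W_F$ at one large set at a
time, in order of decreasing cardinality. As in \eqref{eq:split}, the quotient
at the step $F$ is a sum of copies of
$\big(C_{<F}(\theta(F),\theta)\otimes C'\big)[1]$, where $C'$ involves only
chains above $F$. By $(*)$ and the K\"unneth formula, its top is at most
$$
(\theta(F)-m)+(d-\theta(F)-1)+1=d-m.
$$

\medskip
\emph{Proof of} (c): Let $P,L,\cM$ be as in Proposition \ref{Prop:Elim}.
Enlarge $X'_G$ to $X_G$ at one set $G\in\cM$ at a time, now in order of
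increasing cardinality. Along a chain, the spaces $X_F$ and $X'_F$ form two
flags of $W$, and so they have a common adapted basis. Thus the description of
the quotient given before \eqref{eq:split} applies. At the step $G$ we have
$$
\cK'_G/\cK_G=\gr_G^{\theta(G)}U\otimes Y,\qquad Y=X_G/X'_G.
$$
For $F$ comparable with $G$, intersect the current subspace of $W$ at $F$ with
$X_G$, and take the image in $Y$. If $F\subsetneq G$, the current subspace is
$X_F$. By \eqref{eq:step} the image is $Y$ if $P\subseteq F$. It is $0$
otherwise, since then $X_F=X'_F\subseteq X'_G$. If $F\supsetneq G$, the current
subspace is $X'_F$. The image is $Y$ if $F$ is large or contains $L$. Otherwise
$F\in\cM$, and \eqref{eq:step} gives $X'_F\cap X_G=X'_G$, so the image is $0$.

Hence the quotient complex is a sum of copies of $(A\otimes B)[1]$, where
$$
A=C_{<G}\big(\theta(G),\,\theta-\chi_P\big),\qquad
B=C_{>G}\big(d-1-\theta(G),\,\theta-\theta(G)-\beta\big).
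$$
Here $\beta(F)=1$ if $F$ is large or contains $L$, and $\beta(F)=0$ otherwise.
It remains to show that $\tp A\le0$ and $\tp B\le d-m-1$.

\smallskip
Put $e=\theta(G)\le m$ and $\psi=\theta-\chi_P$, so that $\psi(G)=e-1$. Let
$\widetilde A=C(W_G^{\otimes e}(\psi))$ be formed with \emph{all} nonempty
$F\subsetneq G$. By Proposition \ref{Prop:Low}, $\tp\widetilde A\le0$. Let $A'$
be the subcomplex obtained by replacing the coefficient space with zero at each
$F$ with $\overline F=G$. By Lemma \ref{Lem:Closed}, $A'$ and $A$ have the same
homology. If $\overline F=G$, then $\psi(F)\ge e-1$, and the space we removed
is nonzero only if $\psi(F)=e-1$. Restore these spaces in order of increasing
cardinality. The quotient at the step $F$ is $C(W_F^{\otimes e}(\psi))[1]$,
formed on the ground set $F$. Its top is at most $1$, again by Proposition
\ref{Prop:Low}. So for $j\ge1$ both ends of the exact sequence
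$$
H_{j+1}(\widetilde A/A')\longrightarrow H_j(A')\longrightarrow
H_j(\widetilde A)
$$
vanish, and $\tp A\le0$.

\smallskip
For $B$, start with the threshold $\theta-\theta(G)-\chi_L$. Its value at $E$
is $d-1-\theta(G)$, so by $(*)$ the resulting complex has top at most $d-m-1$.
To reach $B$, lower the threshold by one at each large $F\supsetneq G$ with
$L\not\subseteq F$, in order of decreasing cardinality. Apply \eqref{eq:split}
at the step $F$. The first factor is the complex of
$(W_F/W_G)^{\otimes(\theta(F)-\theta(G))}$ with threshold $\theta-\theta(G)$.
Since $\theta(G)\ge1$ and $\theta(F)\ge m+1$, its top is at most
$$
\max\{0,\theta(F)-\theta(G)-m\}\le\theta(F)-m-1
$$
by $(*)$. Hence the quotient has top at most
$$
(\theta(F)-m-1)+(d-\theta(F)-1)+1=d-m-1.
$$
Therefore $\tp B\le d-m-1$, and (c) is proved.
\end{proof}

\begin{Corollary}\label{Cor:Van}
Let $U$ be $W^{\otimes d}$ or $(N^*)^{\otimes d}$. Let $k\ge0$ and $a\in\ZZ^n$
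be such that $U(kr-a)$ has degree zero. Then
$\tp C(U(kr-a))\le\max\{0,d-k\}$.
\end{Corollary}

\begin{proof}
For $k=0$ use Proposition \ref{Prop:Mon}. For $k\ge1$ and $U=W^{\otimes d}$ use
Theorem \ref{Thm:Van}. The image of $V_F^*$ in $N^*$ is the annihilator of
$N_{E\setminus F}$. Hence $(N^*)^c$ plays the role of $W$ for the dual
representation $V^*\to N^*$, whose rank function is $r^c(F)+\dim V_F$. The
remaining case is Theorem \ref{Thm:Van} for this representation.
\end{proof}

\section{Base rings of representable polymatroids are Koszul}

Let $R=K[\cB(\cP)]$, with graded maximal ideal $\mathfrak m$. An integer base
of a sum of integer polymatroids is a sum of integer bases of the summands
\cite[Chapter 46]{S}. Therefore $R_k$ has as a basis the monomials
${\bf x}^bt^k$ with $b\in\ZZ^n$, $b(E)=kr(E)$ and $b\le kr$ as set functions.

For a filtered space $U$ and $k\in\ZZ$, consider the cochain complex
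$$
\Gamma(U)_k=\bigoplus_a C(U(kr-a))^*,
$$
where $a\in\ZZ^n$ runs over the vectors for which $U(kr-a)$ has degree zero. If
${\bf x}^bt^l\in R$, then $lr-b\ge0$, so there is an inclusion
$$
C\big(U((k+l)r-a-b)\big)\subseteq C\big(U(kr-a)\big).
$$
Let ${\bf x}^bt^l$ act by the transpose of this inclusion. Then
$\Gamma(U)=\bigoplus_k\Gamma(U)_k$ is a bounded complex of graded $R$-modules.
The functor $\Gamma$ is contravariant, and it takes resolutions to exact
sequences. It is unchanged by modular twists, and
$\Gamma(U(r))=\Gamma(U)(1)$.

For $k\ge0$, the complex $C(K(kr-a))$ has no homology in positive degrees by
Proposition \ref{Prop:Mon}. Its zeroth homology is $K$ if $a\le kr$, and is
zero otherwise. Thus $\Gamma(K)_{\ge0}$ is quasi-isomorphic to $R$, and
$\Gamma(K)_{\ge1}$ to $\mathfrak m$.

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
For a bounded complex $M$ of graded $R$-modules, put
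$\Tor_p(M)=H_p(M\otimes^{\mathbf L}_RK)$, where cohomological degree $j$ counts
as homological degree $-j$. Say that $M$ is \emph{$s$-regular up to $\ell$} if
$\Tor_p(M)_q=0$ whenever $p+s<q\le\ell$. We prove the following two statements
by induction on $\ell$.
\begin{enumerate}
\item[(i)$_\ell$] The $R$-module $K$ is $0$-regular up to $\ell$.
\item[(ii)$_\ell$] For all $d\ge0$, the complexes
$\Gamma(W^{\otimes d})_{\ge0}$ and $\Gamma((N^*)^{\otimes d})_{\ge0}$ are
$d$-regular up to $\ell$.
\end{enumerate}
Both are trivial for $\ell<0$, and the statements (i)$_\ell$ together say that
$R$ is Koszul. Assume (ii)$_{\ell-1}$.

Let $U$ be $W^{\otimes d}$ or $(N^*)^{\otimes d}$, and let $k\ge\max\{1,d\}$.
By Lemma \ref{Lem:Res} there is a finite exact sequence
$$
\cdots\to\Gamma(T^1)_{\ge0}\to\Gamma(T^0)_{\ge0}\to\Gamma(U(kr))_{\ge0}\to0
$$
in which $\Gamma(T^u)_{\ge0}$ is $u$-regular up to $\ell-1$. Hence
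$\Gamma(U(kr))_{\ge0}$ is $0$-regular up to $\ell-1$. Shifting the grading by
$k\ge1$, we obtain that
\begin{equation}\label{eq:tail}
\Gamma(U)_{\ge k}\ \text{ is $k$-regular up to $\ell$.}
\end{equation}
For $d=0$ and $k=1$, this says that $\mathfrak m$ is $1$-regular up to $\ell$.
This gives (i)$_\ell$.

Statement (ii)$_\ell$ is clear for $d=0$, so let $d\ge1$. By \eqref{eq:tail},
it suffices to show that $\Gamma(U)_{\ge k}/\Gamma(U)_{\ge k+1}$ is $d$-regular
up to $\ell$ for $0\le k<d$. This quotient is a complex annihilated by
$\mathfrak m$, so it is quasi-isomorphic to its cohomology. By Corollary
\ref{Cor:Van}, the cohomology is a direct sum of copies of $K(-k)$ placed in
cohomological degrees $j\le d-k$. Such a copy contributes
$\Tor_{p+j}^R(K,K)_{q-k}$ to $\Tor_p(-)_q$. If $p+d<q\le\ell$, then
$p+j<q-k\le\ell$, and this contribution vanishes by (i)$_\ell$. This proves
(ii)$_\ell$ and completes the induction.
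\end{proof}

Examples \ref{Ex} now give the following consequences.

\begin{Corollary}
Over a field of characteristic zero, the following rings are Koszul, and in
particular are defined by quadrics:
\begin{enumerate}
\item[\textup{(i)}] the base ring of any graphic or regular matroid;
\item[\textup{(ii)}] the coordinate ring of any torus orbit closure in a
Grassmannian, in the Pl\"ucker embedding;
\item[\textup{(iii)}] the ring $K[\cP]$, and the fiber cone of any product of
ideals $I(\cP)$, for discrete polymatroids $\cP$ representable in
characteristic zero.
\end{enumerate}
\end{Corollary}

We have not settled Question \ref{Q:HH} in general. Our argument needs a
representation, and Lemma \ref{Lem:Res} needs symmetric powers to be summands
of tensor powers. It also does not treat the Rees algebra, which is the third
ring in Ficarra's question \cite{F}. The next cases to consider are the
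following.

\begin{Question}
Is the base ring of a discrete polymatroid representable over a field $K$ of
positive characteristic Koszul over $K$?
\end{Question}

\begin{Question}
Let $\cP$ be representable in characteristic zero. Is the Rees algebra of
$I(\cP)$ Koszul?
\end{Question}

\end{document}
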